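# A two-state cellular automaton that classifies the density on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a deterministic cellular automaton on $\{0,1\}^{\mathbb Z}$ that, started from independent Bernoulli($p$) bits with any $p\ne1/2$, converges almost surely to the constant configuration of the majority symbol. The fixation time of a site has a stretched-exponential tail. This settles the one-dimensional existence problem left open by Bušić, Fatès, Mairesse and Marcovici, and gives a density classifier on every group with an element of infinite order.

## 1. Introduction

Let $\mu_p$ be the Bernoulli product measure of density $p$. A cellular automaton (CA) with alphabet $\{0,1\}$ *classifies the density* if the images of $\mu_p$ converge weakly to $\delta_{\mathbf 0}$ for every $p<1/2$ and to $\delta_{\mathbf 1}$ for every $p>1/2$. One rule must work for all $p$, and no extra states are allowed.

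### Previous results

Bušić, Fatès, Mairesse and Marcovici [5] found classifiers on $\mathbb Z^d$ for $d\ge2$ and on regular trees of degree at least 3. On $\mathbb Z$ they conjectured that three specific rules classify the density. They proved a relaxed statement there: for a two-tape automaton of Kari and Le Gloannec [11], one of the tapes converges.

The best previous result I know for the original problem on $\mathbb Z$ is due to Taati [14]. He proved that a CA that erases finite islands of both colours in linear time classifies correctly, almost surely, when $p$ is close enough to 0 or 1. For the Gács–Kurdyumov–Levin and modified traffic rules, his range is $\min(p,1-p)<24^{-2}$.

In related work, Hellouin de Menibus and Sablik [9] built automata with prescribed limit measures, and automata whose limit measures depend on the density of a special state. On finite rings no CA classifies every input [12]. Fatès [7] obtained any prescribed accuracy with a probabilistic rule whose parameter depends on the size of the ring.

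### New results

**Theorem 1.** There is a CA $F$ on $\{0,1\}^{\mathbb Z}$, fixing $\mathbf 0$ and $\mathbf 1$, with the following property. Let $p\ne1/2$, and let $c=1$ if $p>1/2$ and $c=0$ otherwise. There is a constant $C_p$ such that, for all $t\ge0$,
$$\mu_p\{x: F^s(x)_0\ne c\text{ for some }s\ge t\}\le C_p\exp(-t^{1/31}).\tag{1}$$
In particular $F$ classifies the density, and almost surely every site is eventually constant.

The cases $p=0,1$ are trivial. The rest is the case $U_0=\{0\}$, $U_1=\{1\}$ of the following theorem.

**Theorem 2.** Let $U_0,U_1\subset\{0,1\}^h$ be disjoint and nonempty. There is a CA $F$ on $\{0,1\}^{\mathbb Z}$, fixing $\mathbf 0$ and $\mathbf 1$, that satisfies (1) whenever $0<p<1$ and $\mu_p(U_c)>\mu_p(U_{1-c})$.

**Corollary 3.**

1. Every countable group with an element of infinite order has a CA that classifies the density. A countable solvable or linear group has one if and only if it is not locally finite.
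2. Theorem 1 holds with any rational threshold in $(0,1)$ in place of $1/2$.
3. Fix $p\neq1/2$. On $\mathbb Z/n\mathbb Z$ with Bernoulli($p$) input, the rule of Theorem 1 reaches the correct constant configuration in $O((\log n)^{31})$ steps with probability $1-O(n^{-2})$.

Part 1 covers all the lattices and trees of [5]. Our rule has a very large radius. We do not settle the conjecture of [5] about its three specific rules, or the continuous-time problem on $\mathbb Z$.

### Method and sources

The automaton takes unbiased samples of its input at marker words that can occur only at time 0. It erases everything else, including parts of the input that imitate a running computation. It then repeatedly recolours any monochrome run that is shorter than both its neighbours.

This coalescence process is a discrete form of a model of Holroyd, studied in [2]; see also [4]. Its independence of the order of moves is proved in [2]. It is also increasing for the sitewise order, a property familiar from sieve filters in signal processing [3]. We show that it amplifies every bias. The proof uses the Kahn–Kalai–Linial argument [10], a local modification in the style of [1], and a multiscale argument in the style of [8, 14, 2].

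Recognising structures created at time 0 by comparing ages is an idea of Delacourt, Poupet, Sablik and Theyssier [6]. Encodings of auxiliary states in the original alphabet appear in [9]. We need versions of these devices that use few particles and eventually disappear, and we construct them in full.

All intervals of sites are intervals of integers.

## 2. Seeds and votes

Let $N\ge10$ be an absolute constant, to be chosen in Section 7. Fix $n>\max(h,N)$. A *marker* is a word
$$1^n\,010\,w\,0,\qquad w\in U_0\cup U_1 .$$
Markers have length $k=n+h+4>N$ and contain $101$. Two occurrences of markers cannot overlap. Indeed, a suffix of a marker that is also a prefix of a marker ends in 0, so it begins with $1^n$, and $1^n$ occurs in a marker only at its start.

A *seed* of $x\in\{0,1\}^{\mathbb Z}$ is a site where a marker starts. Its *vote* is $c$ if $w\in U_c$. Let $S$ be the set of seeds. The intervals between consecutive seeds are *gaps*.

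Let $x\sim\mu_p$ with $0<p<1$. The probability that a given interval contains no seed is exponentially small in its length. Almost surely there are arbitrarily long gaps in both directions.

Replacing the word $w$ at a seed by another word of $U_0\cup U_1$ does not change $S$. Hence, given $S$, the votes are independent Bernoulli variables with parameter
$$q=\mu_p(U_1)/\mu_p(U_0\cup U_1).$$
Define a colouring $\eta\in\{0,1\}^{\mathbb Z}$ by letting $\eta_i$ be the vote of the last seed at or before $i$.

## 3. Coalescence

A colouring $\eta$ has a *wall* at $i$ if $\eta_{i-1}\ne\eta_i$. If $a<b$ are consecutive walls, then $[a,b)$ is a *run* of length $d=b-a$. It is *removable* if there is no wall in
$$[a-d,a)\cup(b,b+d).$$
That is, its left neighbour is longer and its right neighbour is at least as long. This depends only on the colours in its *zone* $[a-d-1,\,b+d-1]$.

A *move* flips a removable run, deleting its two walls. A *legal sequence* is a finite succession of moves. An *$\ell$-sequence* is a legal sequence whose moves have length at most $\ell$.

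**Lemma 4** (cf. [2]). If $\sigma$ and $\tau$ are legal sequences from $\eta$, then so is $\sigma$ followed by the moves of $\tau$ not in $\sigma$. In particular, all legal sequences that delete a given wall do so by the same move.

*Proof.* Distinct removable runs share no wall, and moves create no walls. So a removable run stays removable until it is flipped.

Let $I$ be the first move of $\tau$. It follows that $\sigma$, followed by $I$ if $I\notin\sigma$, is legal. Also $I$ followed by $\sigma\setminus I$ is legal, and it gives the same colouring. Now apply induction on the length of $\tau$, starting from the colouring after $I$. ∎

We call this operation *combining* the sequences.

An *$\ell$-barrier* is a monochrome interval of $\ell+1$ sites. A move of length at most $\ell$ never meets an $\ell$-barrier. If it lies between two $\ell$-barriers, its zone lies in their convex hull. We consider only colourings that have, for every $\ell$, such barriers arbitrarily far in both directions.

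Let $\eta^\ell$ be obtained from $\eta$ by flipping every interval that occurs as a move in some $\ell$-sequence. Each site lies in finitely many such intervals. The map $\eta\mapsto\eta^\ell$ commutes with shifts and with exchanging the colours.

**Lemma 5.**

1. Suppose that an $\ell$-sequence produces two disjoint $\ell$-barriers. Extend it by moves of length at most $\ell$ between them until none is available. The result agrees with $\eta^\ell$ on the convex hull of the barriers.
2. Every run of $\eta^\ell$ is longer than $\ell$.
3. Suppose that $\eta\le\zeta$ sitewise, and that arbitrarily far in both directions there are intervals that are $\ell$-barriers for both. Then $\eta^\ell\le\zeta^\ell$.

*Proof.* For part 1, append any other $\ell$-sequence using Lemma 4. No appended move meets a barrier. None lies between the barriers, since the first such move would already have been available.

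For parts 2 and 3, fix two barriers. List the intervals of at most $\ell$ sites between them by increasing length, breaking ties from left to right. For each interval $I=[a,b)$ in turn, apply the gate
$$z_i\leftarrow\operatorname{maj}(z_{a-1},z_i,z_b),\qquad i\in I,$$
to the current colouring $z$.

We claim that when $I$ is reached, no earlier interval of the list is a run. Assume this for $I$. The gate changes something only if $z_{a-1}=z_b$ and $I$ contains a run of the other colour. That run must be $I$ itself. Conversely, if $I$ is a run, the gate flips it. In that case each neighbour of $I$ either comes later in the order or is longer than $\ell$, so $I$ is removable. The merged run is longer than $I$, so the claim persists.

Thus the gates perform an $\ell$-sequence that leaves no run of length at most $\ell$ between the barriers. By part 1 they compute $\eta^\ell$ there. This proves part 2. Part 3 follows because the gates are increasing and are the same for $\eta$ and $\zeta$. ∎

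## 4. Coalescence amplifies every bias

In this section $S$ is the seed set of $x\sim\mu_p$. We take the votes from a separate family $(v_i)_{i\in\mathbb Z}$ of independent Bernoulli($q$) variables, independent of $x$, using $v_i$ only when $i\in S$. This gives the same law for $(S,\eta)$ as in Section 2, and lets us vary $q$ with $p$ fixed.

**Lemma 6.** If $1/2<q<1$, then $\varepsilon(\ell):=\mathbb P(\eta^\ell_0=0)\to0$ as $\ell\to\infty$.

*Proof.* Fix $q_1\in(1/2,1)$. All estimates below are uniform in $q\in[1/2,q_1]$, and constants do not depend on $\ell$.

Put $f=\eta_0^\ell$ and $\theta(q)=\mathbb Ef$. By symmetry, $\theta(1/2)=1/2$. By Lemma 5, $f$ is increasing in the votes, since long gaps supply common barriers. A variable is *pivotal* if flipping it changes $f$. Let $\pi_i$ and $\xi_i$ be the probabilities that $v_i$ and $x_i$, respectively, are pivotal.

*Step 1: each vote has small influence.* By stationarity and Lemma 5(2), we have $\mathbb P(\eta^\ell_0\ne\eta^\ell_j)\le j/\ell$ for $j\ge0$. Hence
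$$q(1-q)\pi_i=\operatorname{Cov}(f,v_i)=\operatorname{Cov}(\eta_j^\ell,v_{i+j})\le \operatorname{Cov}(f,v_{i+j})+j/\ell .$$
Averaging over $0\le j<m$ and applying Cauchy–Schwarz gives
$$q(1-q)\pi_i\le m^{-1/2}+m/\ell .$$
Thus $\sup_i\pi_i\to0$ as $\ell\to\infty$.

*Step 2: votes control the influence of $x$.* Let $\pi_i'$ be the probability that $i$ is a seed and the vote of the preceding seed is pivotal. We claim that
$$\xi_i\le C(\pi_i+\pi_i').\tag{2}$$

Let $E_i$ be the event that $i$ is a seed and that, with $a$ the preceding seed, setting $v_a=v_i=c$ gives $f=c$ for both $c=0$ and $c=1$. On $E_i$, at least one of the four values of $(v_a,v_i)$ makes one of these two votes pivotal. Therefore
$$(1-q_1)^2\,\mathbb P(E_i)\le\pi_i+\pi_i'.$$

Obtain $x^*$ from $x$ by writing a fixed marker on $[i,i+k)$. Let $a<i<b$ be the seeds of $x^*$ adjacent to $i$. Markers do not overlap, so $a\le i-k$ and $b\ge i+k$. Consequently $x^*$, $x$, and $x$ with bit $i$ flipped give the same colouring outside $[a,b)$.

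If $x_i$ is pivotal, Lemma 5(3) shows that colouring all of $[a,b)$ with $c$ forces $f=c$. So $(x^*,v)\in E_i$. The law of $x^*$ is that of $x$ conditioned on an event of fixed positive probability. Hence $\xi_i\le C\,\mathbb P(E_i)$, which proves (2).

Each seed has exactly one successor, so $\sum_i\pi_i'=\sum_i\pi_i$. Also, for every $m$,
$$\pi_i'\le\mathbb P(S\cap[i-m,i)=\emptyset)+m\sup_j\pi_j .$$
Let $\delta_\ell$ be the supremum of all the $\pi_i$ and $\xi_i$. We conclude that $\delta_\ell\to0$ and that $\sum_i(\pi_i+\xi_i)\le C\sum_i\pi_i$.

*Step 3: the total influence is large.* We use hypercontractivity in the following form [13, Chapter 10]. Take independent bits whose two values each have probability at least $\alpha>0$, and put $\gamma=\alpha^{1/4}/\sqrt3$. The coefficients of a function $g$ in the orthonormal product basis satisfy
$$\sum_A\gamma^{2|A|}\hat g(A)^2\le\|g\|_{4/3}^2 .$$
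For bounded $g$, this extends to countably many bits by martingale convergence.

Let $j$ be one of our variables, with pivotal probability $\iota_j$, and let $\mathbb E_j$ average over it. The function $g=f-\mathbb E_jf$ is bounded in absolute value by the indicator that $j$ is pivotal. So
$$\sum_{A\ni j}\hat f(A)^2\le\iota_j,\qquad \sum_{A\ni j}\gamma^{2|A|}\hat f(A)^2\le\iota_j^{3/2}.$$
Sum over $j$, using the first bound for $|A|>m$ and the second for $1\le|A|\le m$. For every $m\ge1$, this gives
$$\operatorname{Var}f\le C\left(m^{-1}+\gamma^{-2m}\delta_\ell^{1/2}\right)\sum_i\pi_i .\tag{3}$$

*Step 4: conclusion.* Raise the parameter on finitely many votes only, and apply Russo's formula. Since $f$ is increasing in the votes, this shows that $\theta'\ge\sum_i\pi_i$ wherever the derivative exists. As $\theta$ is nondecreasing,
$$\int_{1/2}^{q_1}\sum_i\pi_i\,dq\le1 .$$
Suppose that $\theta(q_1)\le1-\delta$ for some $\delta>0$ and infinitely many $\ell$. For these $\ell$ we have $\operatorname{Var}f\ge\delta/2$ throughout $[1/2,q_1]$. By (3) the integrand then tends to infinity uniformly, a contradiction. ∎

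We now make this convergence local and quantitative. Put $\kappa=274$ and $\Lambda=4\kappa=1096$.

**Proposition 7.** Let $1/2<q<1$. There are $L_0\ge k$ and $C$ such that, for every $j\ge0$ and $L=\Lambda^jL_0$, the following both hold with probability at least $1-C2^{-2^j}$.

(a) Some $L$-sequence with all its zones in $[-3\Lambda L,3\Lambda L]$ gives colour 1 to $[-2L,2L]$.

(b) For every $\ell\ge L$, the colouring $\eta^\ell$ equals 1 on $[-2\ell,2\ell]$.

*Proof.* Say that a window $[u,u']$ *$\ell$-certifies* an interval $Y$ if there are a seed $s\in[u,u']$ and an $\ell$-sequence such that

- $Y$ and all the zones of the sequence lie in $[s,u']$, and
- $Y$ has colour 1 after the sequence.

This event depends only on the $x_i$ and $v_i$ with $i\in[u,u'+k)$. It is preserved when the window or $\ell$ is enlarged. If several intervals of more than $\ell$ sites are $\ell$-certified, the combined sequence gives all of them colour 1. Define
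$$\beta(\ell,R)=\mathbb P\big([-R,R]\text{ does not $\ell$-certify }[0,\ell]\big).$$

*Step 1: an initial scale.* For positive integers $A,m$ and $R\ge\ell\ge k$, we claim that
$$\beta\big(A\ell,\;A\ell+(3m+1)R\big)\le2\beta(\ell,R)^m+(A+1)\varepsilon(\ell).\tag{4}$$

Consider the points $z=-3iR$ and $z=A\ell+3iR$, for $1\le i\le m$. The events that $[z-R,z+R]$ $\ell$-certifies $[z,z+\ell]$ are independent. Except with probability $2\beta(\ell,R)^m$, one of them holds on each side of $[0,A\ell]$. Combine the two sequences and extend as in Lemma 5(1). This produces $\eta^\ell$ on $[0,A\ell]$, with all zones inside the larger window.

By Lemma 5(2), if $\eta^\ell$ has a 0 in $[0,A\ell]$, then it has one at one of the points $0,\ell,\dots,A\ell$. This proves (4).

Choose $\ell_0\ge k$ such that $\varepsilon(\ell)\le1/84$ for all $\ell\ge\ell_0$. By Lemma 5, $\lim_{R\to\infty}\beta(\ell_0,R)\le2\varepsilon(\ell_0)$. So we can choose $R_0\ge\ell_0$ with $\beta(\ell_0,R_0)\le1/2$. Set
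$$\ell_{i+1}=20\ell_i,\qquad R_{i+1}=20\ell_i+10R_i .$$
By (4) with $A=20$ and $m=3$, we have $\beta(\ell_i,R_i)\le1/2$ for all $i$. Since
$$R_{i+1}/\ell_{i+1}=1+\tfrac12R_i/\ell_i,$$
we have $R_i\le3\ell_i$ for large $i$. For such $i$, apply (4) with $A=1$, $m=30$ and $R=3\ell_i$ to get
$$\beta(\ell_i,\kappa\ell_i)\le2^{-29}+2\varepsilon(\ell_i).$$
Write $b(L)=\beta(L,\kappa L)$. By Lemma 6 we can fix $L_0\ge k$ with $b(L_0)\le2^{-28}$.

*Step 2: passing to the next scale.* Let $L\ge k$ and $L'=\Lambda L$. Call $z\in L\mathbb Z$ *$L$-good* if $[z-\kappa L,z+\kappa L]$ $L$-certifies $[z,z+L]$. These events are independent for points at distance at least $3\kappa L$.

There are $5\Lambda<2^{13}$ points of $L\mathbb Z$ in $[-2L',3L')$. Except with probability $2^{26}b(L)^2$, no two bad ones are at distance $3\kappa L$ or more. In that case, combine the sequences of the good ones. The result has colour 1 on $[-2L',3L']$ outside an interval $J$ of at most $3\kappa L+1\le L'$ sites.

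If $J$ misses $[0,L']$, then $[0,L']$ is certified. Otherwise $[-2L',-L']$ and $[2L',3L']$ are $L'$-barriers of colour 1. Perform moves of length at most $L'$ between them until none is available. Moves create no walls, so any remaining run of 0s between them would lie in $J$. This is impossible by Lemma 5.

In both cases $[-\kappa L',\kappa L']$ $L'$-certifies $[0,L']$. Hence $b(\Lambda L)\le2^{26}b(L)^2$. With $L_j=\Lambda^jL_0$, it follows that $b(L_j)\le2^{-2^j}$.

*Step 3: all scales together.* With probability at least $1-C2^{-2^j}$, for every $i\ge j$ all points of $L_i\mathbb Z\cap[-2L_{i+1},2L_{i+1})$ are $L_i$-good. Combining their sequences gives colour 1 to $[-2L_{i+1},2L_{i+1}]$. For $i=j$, this proves (a).

For $L_i\le\ell\le L_{i+1}$, the combined sequence is an $\ell$-sequence, and no further move of length at most $\ell$ can change that interval. This proves (b). ∎

## 5. An automaton with auxiliary states

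We define a CA $G$ on a finite alphabet $B$. Its radius depends on $N$, but **the alphabet $B$ does not**.

Each site carries a colour in $\{0,1\}$ and at most one particle of each of the following kinds. A site without particles is *blank*.

- **Posts** do not move. A post has three flags: *sealed on the left*, *sealed on the right*, and *started*.
- The **right system** consists of *right fronts* of velocity $+1$, *outgoing echoes* of velocity $-3$, and *returning echoes* of velocity $+3$. A front is *armed* or *disarmed*. A right front also carries a *paint bit*.
- The **left system** is the mirror image of the right system, without paint bits.
- **Heads and pebbles** are described below.

The fronts and echoes will erase the contents of each gap and paint it with its vote. The heads and pebbles will then carry out the coalescence. One step of $G$ consists of four phases.

### Phase 1: agents

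A post at $a$ starts once it is sealed on both sides. If sites $a-1$ and $a$ then have the same colour, the post disappears at once. Otherwise it becomes an *agent*, by creating a head and two pebbles at $a$.

The head is a finite automaton that walks at unit speed, reads adjacent sites, and can carry a pebble. It keeps the pebbles at $a\pm(d-1)$, where initially $d=1$. It runs the following program, one elementary step at a time.

- **A1.** Go to $a$ and record whether a head is waiting at $a-1$.
- **A2.** Walk to the left pebble and inspect $a-d$. If there is a post, go to A5 when a waiting head was recorded, and to A1 otherwise. If there is no post, go to A3.
- **A3.** Walk to the right pebble and inspect $a+d$. While there is a post there, *wait*. If the head of that post gives a release signal, go to A6. Once there is no post, go to A4.
- **A4.** Move both pebbles one site outwards, increasing $d$ by 1. Go to A1.
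- **A5.** *Commit* to the move $[a-d,a)$. Starting from $a$, walk left and flip the colours of this interval, each time flipping the site to the left of the head. Return to $a$, release the waiting head, and go to A6.
- **A6.** Bring the pebbles back to $a$. Then disappear, together with the pebbles and the post.

Each head and pebble is tagged as being left of, at, or right of its own post. The nine particle–tag pairs count as different kinds. An agent never steps onto another post, and its particles disappear with its post. The tag therefore identifies the owner, and the program is a local rule.

On configurations where the program does not make sense, complete it to a local rule in any way that respects the following restrictions.

**(R)** Heads and pebbles move by at most one site, never move onto an unstarted post, and are created only at a post as it starts. A post starts only when sealed on both sides. Otherwise an unstarted post is unchanged. No posts are created, and fronts and echoes are untouched. The colour of $z$ changes only if there is a head at $z+1$.

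### Phase 2: signals

Fronts and echoes move continuously during the time interval $(t,t+1]$. Whenever particles meet at a point, the following rules are applied there, in order.

1. If there is a post, every disarmed front is deleted. If such a front arrives together with a returning echo of its own system, the post is sealed on the side from which they came. The post is then deleted if there is an armed front.
2. Each remaining front absorbs the echoes of its own system at that point. It becomes armed if one of them is returning.
3. A returning echo is deleted if there is a post, or an outgoing echo of its own system. After that, if there is a post, outgoing echoes are reflected and become returning echoes.
4. If both a right front and a left front remain, they *cross*: both become disarmed, and each emits an outgoing echo.

A crossing at position $z$ and time $\tau$ has $z\pm\tau\in\mathbb Z$, and hence $z\pm3\tau\in\mathbb Z$. Posts are at integer positions. So all particles have integer positions at integer times, and all collision times lie in $\frac1{12}\mathbb Z$. Thus this phase is a CA.

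### Phase 3: sweeping

Each front erases all heads and pebbles on its site and on the site it has just left. A right front also gives these two sites the colour of its paint bit. Conflicts between right fronts may be resolved arbitrarily, since they will not occur.

### Phase 4: thinning

Apply the following rules in order.

- **T1.** Delete an echo of the right system at $z$ if there is an echo of the same kind at some $z'\in(z,z+N)$ with no right front in $[z,z']$. Treat the left system symmetrically.
- **T2.** Delete every head or pebble that lies in a window of $N$ sites containing more than nine heads and pebbles.
- **T3.** Give colour 0 to every run $[a,b)$ of 1s such that $b-a<N$ and $[a,b]$ contains no particle.

This completes the definition of $G$.

Call a configuration *spaced* if its posts are at least $N$ apart, and likewise its right fronts and its left fronts. Call it *tidy* if, in addition, no front shares a site with a post. A *defect* is a site that carries a particle or is a wall of the colouring. A configuration is *sparse* if every window of $N$ sites contains at most 100 defects.

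**Lemma 8.** $G$ maps every spaced configuration to a tidy, sparse one.

*Proof.* Posts and fronts are never created and have constant velocities. Together with collision rule 1, this gives tidiness.

A window of $N$ sites contains at most one post and one front of each direction. By T1 it contains at most three echoes of each of the four kinds: one on each side of the relevant front and one at it. By T2 it contains at most nine heads and pebbles. This makes at most 24 particles.

By T3, at most 24 runs of 1s have both walls in the window. So the window contains at most 50 walls, and at most 74 defects. ∎

## 6. Analysis of $G$

A configuration is *prepared from $x$* if it is obtained from an arbitrary tidy configuration as follows. First delete all particles within distance $N$ of a seed of $x$. Then place at each seed

- an unsealed, unstarted post,
- an armed left front, and
- an armed right front whose paint bit is the vote.

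The result is spaced. The new fronts are *true*, and all other fronts are *false*. The *origin* of a front is its position at time 0. No collision rule is applied at time 0.

Throughout this section, $G$ starts from a configuration prepared from $x$, and $x$ has infinitely many seeds in both directions. Collision rule 1 and tidiness give the following fact.

**(F)** If a front has survived until time $\tau$, then from time $\tau$ on there is no post at any point it visited up to time $\tau$, except possibly at the origin of a true front.

### 6.1 Cleaning the gaps

**Lemma 9.** Let a right front $R$ with origin $y$ emit an echo $e$ at time $\tau$. Consider the period after $\tau$, up to and including the next instant at which $R$ crosses a front or is deleted.

In this period, $e$ can be lost before reaching $R$ only if another right front absorbs it while it is outgoing. The first returning echo of the right system to reach $R$, if there is one, is $e$. It arrives at time
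$$2\tau+(y-y'),$$
where $y'$ is the position of the post that reflected it. Here $y'\le y$, and $y'<y$ if $R$ is false. The mirror statement holds for left fronts.

*Proof.* While $e$ exists, the open interval between $e$ and $R$ contains no post and no particle of the right system. Nothing is created inside such an interval, so it suffices to check its two ends.

At the right end, $R$ absorbs outgoing echoes and deletes posts, unless it is itself deleted.

At the left end, suppose first that $e$ is outgoing. It deletes any returning echo it meets. A post that survives the meeting reflects $e$, and a right front that survives the meeting absorbs $e$. Once $e$ is returning, nothing can overtake it.

This proves the assertion about the interval. It follows that T1 does not delete $e$, and that rule 3 does not delete it before it reaches $R$.

If another right front $R'$ absorbs $e$, the interval between $R'$ and $R$ stays empty in the same sense. During the period, $R'$ then meets no post and absorbs every returning echo that could otherwise reach $R$.

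Finally, $e$ starts at $y+\tau$. If it is reflected at $y'$ and reaches $R$ at time $s$, then
$$3(s-\tau)=(y+\tau-y')+(y+s-y').$$
This gives the stated time. The bounds on $y'$ follow from (F). ∎

**Lemma 10.** Let $a<b$ be consecutive seeds, and let $g=b-a$.

1. The posts at $a$ and $b$ stand, unstarted, up to and including time $g$. The two true fronts in the gap survive until time $g$. At that time, and not before, $a$ is sealed on the right and $b$ on the left.
2. At each integer time $t\le g$, all posts, heads and pebbles in $(a,b)$ lie in $(a+t,b-t)$.
3. At time $g$, the interval $(a,b)$ is blank, and $[a,b)$ has the colour of the vote at $a$. No front or echo enters $(a,b)$ afterwards.

We call the gap *clean* from time $g$ on.

*Proof.* We use induction over the times in $\frac1{12}\mathbb Z$, for all gaps at once. Assume the statements before time $s\le g$. The posts at $a$ and $b$ have stood unstarted so far. By (R) and the collision rules, no particle has entered the gap from outside.

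*The end posts survive.* A right front reaching $b$ at time $s$ has origin $b-s$. It crossed the true left front at time $s/2$. Its last crossing was therefore at a time $\tau\ge s/2$. By Lemma 9, it is disarmed on arrival. It can seal $b$ only if it is true, in which case $s=g$.

The mirror argument applies at $a$. The same argument applies in each adjacent gap that is not yet clean, and clean gaps contain no fronts. So both posts survive.

*The true fronts survive.* Let $R$ be the true right front. No right front lies behind it in the gap. By Lemma 9, after a crossing at time $\tau$ its echo is reflected at $a$ and returns at time $2\tau$, unless $R$ crosses again or is deleted first.

Suppose that $R$ is disarmed when it meets a post at $a+s<b$. Let $\tau<s$ be the time of its last crossing. Then $s\le2\tau$. The left front crossed at time $\tau$ had already visited $[a+\tau,a+2\tau]$, which contains $a+s$. By (F), the site $a+s$ is a seed, a contradiction. The true left front is treated in the same way.

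*The signals disappear at time $g$.* Every left front in the gap has origin at most $b$. So the last crossing of $R$ is with the true left front, at time $g/2$. The resulting echo reaches $b$ together with $R$ at time $g$, and seals it.

When that echo is reflected at $a$, there is no other echo of the right system between $a$ and $R$, by the proof of Lemma 9. None appears there later. Particles of the right system ahead of $R$ can pass neither $R$ nor $b$. So the right system has vanished from the gap at time $g$, and so has the left system. Thereafter all fronts and echoes are confined to gaps that are not yet clean.

*Posts, heads and pebbles.* For posts, part 2 follows from (F). Suppose that part 2 holds at an integer time $t$. By (R), after Phase 1 all heads and pebbles in the gap lie in $[a+t,b-t]$. In Phase 3 the true fronts clear the two outermost sites at each end of this interval. Once $(a+t,b-t)$ contains no site, no head or pebble can appear. This proves part 2.

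*Colours.* We claim that $[a,a+t]$ has the colour of the vote at each integer time $1\le t<g$. In the step from $t$ to $t+1$, heads cannot change $[a,a+t)$, by part 2 and (R). If $t+1<g$, then $R$ paints $a+t$ and $a+t+1$. The other right fronts in the gap are at least $N$ sites ahead of $R$, and fronts in other gaps do not paint $[a,b)$. Rule T3 spares a run that contains the post at $a$. This proves the claim.

In the last step there are no heads in $(a,b]$, so no colour changes. This completes part 3. ∎

### 6.2 The agents perform the coalescence

A post at a seed starts only when both adjacent gaps are clean. Its agent moves only between the nearest standing posts, and hence only through clean gaps. We check, by induction on time, that Phases 2–4 do not disturb these agents or the colours of clean gaps.

- Fronts and echoes stay in unclean gaps. Sweeping affects only those gaps and their end posts, which the agents do not visit. Painting affects only the half-open unclean gaps $[a,b)$.
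- Agents at seeds exist only at times $t>N$. By Lemma 10(2), a window of $N$ sites that contains one of their particles contains no head or pebble from an unclean gap. It contains at most one seed, so its heads and pebbles belong to at most three agents. Thus T2 does not apply.
- Inside a maximal union of consecutive clean gaps, every wall is at a post or at a head executing A5. The ends of this union, if any, are posts. Thus T3 does not apply to any run meeting it.

When a post at a seed starts, the colours on its two sides are still those of $\eta$. So the seeds that become agents are exactly the walls of $\eta$.

For a wall $a$ of $\eta$, let $\lambda(a)$ be the length of the move that deletes $a$ in a legal sequence from $\eta$. This is well defined by Lemma 4. Put $\lambda(a)=\infty$ if there is no such move.

**Lemma 11.**

1. Every move committed by these agents occurs in a legal sequence from $\eta$.
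2. The agent at $a$ never occupies or recolours a site at distance greater than $\lambda(a)$ from $a$.
3. Let $[a,b)$ be a move of length $\lambda$ in some legal sequence from $\eta$. Suppose that by time $t$ the agents $a$ and $b$ have started, and no other post stands in $[a-\lambda,b+\lambda)$. Then by time $t+C\lambda^2$ the move has been performed and both agents have disappeared. Here $C$ is an absolute constant.

*Proof.* Posts are never created. So the program maintains the invariant that no other post lies in $(a-d,a+d)$.

For part 1, we show by induction on time that each committed move ends a legal sequence whose other moves were committed earlier.

Suppose that agent $b$ commits to $[a,b)$, with $d=b-a$. The head that it recorded at $b-1$ is still waiting, and belongs to the nearest post on its left, which is $a$. That agent has the same value of $d$ and has passed A2. So no post lies in $[a-d,a)$. By the invariant for $b$, no post lies in $(a,b)\cup(b,b+d)$.

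Neither $a$ nor $b$ belongs to an earlier commitment. Indeed, an agent that has committed never waits or commits again. Its partner waits for that agent until released, and then executes A6.

All other walls of $\eta$ in $[a-d,b+d)$ have lost their posts, so they were deleted by earlier committed moves. Combine the legal sequences for these finitely many moves. Afterwards $[a,b)$ is removable, as required.

For part 2, suppose that $\lambda(a)<\infty$. By part 1 and Lemma 4, the post at the other end of the move deleting $a$ stands until that move is committed. The invariant gives $d\le\lambda(a)$ until then, and $d$ does not change afterwards.

For part 3, neither agent can be committed to any other move. Each pass through the program takes $O(\lambda)$ steps. After $O(\lambda)$ passes, agent $a$ has reached $d=\lambda$ and waits at $b-1$. Agent $b$ also reaches $d=\lambda$, and repeats A1 and A2 until it records that head. Then A5 and A6 take $O(\lambda)$ more steps. ∎

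**Proposition 12.** Let $x\sim\mu_p$ with $0<p<1$ and $\mu_p(U_c)>\mu_p(U_{1-c})$. There is a constant $C$ such that, for each $t$, the following holds with probability at least $1-C\exp(-t^{1/31})$. For every $y$ prepared from $x$ and every $s\ge t$, site 0 of $G^s(y)$ is blank and has colour $c$.

*Proof.* Proposition 7 also holds with the colours exchanged, and Lemmas 10 and 11 hold for arbitrary votes. So we may assume that $c=1$ and $q>1/2$.

Let $L=\Lambda^jL_0$. With probability at least $1-C2^{-2^j}$, conclusions (a) and (b) of Proposition 7 hold, and every gap meeting $[-4\Lambda L,4\Lambda L]$ has length at most $L$. Assume this event, and let $\sigma$ be the sequence in (a).

By time $L+1$, those gaps are clean and all seeds in $[-3\Lambda L,3\Lambda L]$ have started. The sequence $\sigma$ has $O(L)$ moves. Apply Lemma 11(3) to them in order. By time $C_1L^3$, with $C_1$ an absolute constant, all of them have been performed and their agents have disappeared.

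Let $a$ be a wall with $\lambda(a)>L$. It is a wall of $\eta^\ell$ whenever $L\le\ell<\lambda(a)$. By (b), $\lambda(a)$ is finite and
$$|a|\ge2(\lambda(a)-1)>\lambda(a).$$
By Lemma 11(2), its agent never affects site 0. Hence only agents with $|a|\le L$ can affect site 0, and $\sigma$ deletes all of these walls.

So the moves that flip site 0 are exactly the moves of $\sigma$ that contain it. From time $C_1L^3$ on, site 0 is blank and has colour 1.

For large $t$, take the largest $j$ with $C_1(\Lambda^jL_0)^3\le t$. Then $2^j$ is at least a positive constant times $t^{1/(3\log_2\Lambda)}$. Since $3\log_21096<31$, the bound follows. ∎

## 7. Reduction to two states

The alphabet $B$ does not depend on $N$. We can therefore choose $m$ so large that, with
$$D=2m+7,\qquad N=100D+1,$$
we have $(N|B|+1)^{100}\le2^m$. This fixes $N$.

**Lemma 13.** There are sliding block codes $\varphi$, from sparse configurations to $\{0,1\}^{\mathbb Z}$, and $\psi:\{0,1\}^{\mathbb Z}\to B^{\mathbb Z}$, such that for every sparse $y$:

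1. $\psi(\varphi(y))=y$;
2. $\varphi(y)$ does not contain $101$;
3. if $y$ is blank with colour $c$ on $[z-2N,z+2N]$, then $\varphi(y)_z=c$.

*Proof.* A *cluster* is a maximal set of defects whose successive distances are at most $D$. Any 101 successive defects of a cluster would fit in $N$ sites. So a cluster has at most 100 defects, and its convex hull $[i,j]$ has fewer than $N$ sites.

The word $y_i\cdots y_j$ is determined by the relative positions and the symbols of its defects. We can therefore give these words distinct names $b_1\cdots b_m\in\{0,1\}^m$.

To define $\varphi(y)$, write for each cluster the codeword
$$00100\;b_1b_1\,b_2b_2\cdots b_mb_m,$$
which has length $D-2$, starting at $i$. Give any remaining sites of $[i,j]$ the colour of site $j$. Every site outside all codewords and cluster hulls keeps its colour. This rule is local and satisfies part 3.

Between one codeword and the next there is a constant block of length at least 3. So every maximal constant block of $\varphi(y)$ has length at least 2, apart from the single 1 in each header $00100$. This proves part 2.

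It also shows that the occurrences of $010$ locate the codewords. Hence $y_z$ can be recovered from $\varphi(y)$ on $[z-2N,z+2N]$. Extend this decoding rule arbitrarily to all binary windows to obtain $\psi$. ∎

### Proof of Theorem 2

For $x\in\{0,1\}^{\mathbb Z}$, define $\Pi(x)\in B^{\mathbb Z}$ by three local operations.

1. Form $\psi(x)$.
2. Delete every front that shares a site with a post. Then delete every post or front that has another particle of the same kind at distance less than $N$. The result is tidy, and tidy configurations are unchanged.
3. Prepare this configuration from $x$, as in Section 6.

The configuration $\Pi(x)$ is always spaced. By Lemma 8,
$$F=\varphi\circ G\circ\Pi$$
is a well-defined CA on $\{0,1\}^{\mathbb Z}$. It fixes $\mathbf 0$ and $\mathbf 1$.

Let $y$ be tidy and sparse. Every marker contains $101$, so $\varphi(y)$ has no seeds. Therefore $\Pi(\varphi(y))=y$. By Lemma 8 and induction,
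$$F^t(x)=\varphi\big(G^t(\Pi(x))\big)\qquad(t\ge1).$$
Apply Proposition 12, by translation, to the $4N+1$ sites of $[-2N,2N]$. Lemma 13(3) then gives (1). This proves Theorem 2, and with it Theorem 1. ∎

### Proof of Corollary 3

*Part 1.* Let $g$ have infinite order. Run $F$ separately on each left coset of $\langle g\rangle$, as in [5]. This classifies the density.

Conversely, in a locally finite group the neighbourhood of any CA generates a finite subgroup $H$. At every time, the state of a site depends only on the $|H|$ initial bits in its coset. Its expectation is therefore $|H|$-Lipschitz in $p$, uniformly in time, and cannot converge to a step function.

Finally, it is classical that a solvable or linear group whose elements all have finite order is locally finite.

*Part 2.* For the threshold $a/(a+b)$, take $h$ large. Let $U_0$ consist of $a$ words with exactly one 1, and let $U_1$ consist of $b$ words with exactly two. Then
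$$\frac{\mu_p(U_1)}{\mu_p(U_0)}=\frac{bp}{a(1-p)},$$
which exceeds 1 exactly when $p>a/(a+b)$. Apply Theorem 2.

*Part 3.* Let $r$ be the radius of $F$, and let $t=\lceil(3\ln n)^{31}\rceil$. For large $n$ we have $2rt+1\le n$. The state of a site at time $t$ then has the same law on the ring as on $\mathbb Z$. By (1) and a union bound, the ring is in the correct constant configuration at time $t$, except with probability at most $C_pn^{-2}$. ∎
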